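\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cM}{\mathcal M}
\newcommand{\cH}{\mathcal H}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cP}{\mathcal P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\SL}{SL(2,\R)}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\diag}{diag}

\newtheorem{Theorem}{Theorem}
\newtheorem*{NNTheorem}{Theorem}
\newtheorem*{MainTheorem}{Main Theorem}
\newtheorem{Proposition}{Proposition}
\newtheorem{Corollary}{Corollary}
\newtheorem{Lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{Definition}{Definition}
\theoremstyle{remark}
\newtheorem{Example}{Example}

\begin{document}

\title[Sharp integrability of Siegel--Veech transforms]
{Parallel Saddle Connections on Flat Surfaces and the Sharp Integrability of Siegel--Veech Transforms}
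\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which moments of the number of saddle connections of bounded length on a random flat surface are finite. On every stratum of Abelian or quadratic differentials, and on every $\SL$-orbit closure, this number belongs to $L^p$ for all $p<3$. It belongs to $L^3$ only when the orbit closure is a closed orbit.

Large values come from parts of small area cut out by a collection of short parallel saddle connections. For strata we use the classification of such collections to show that the probability of having more than $T$ saddle connections of length at most $L$ is asymptotic to $\kappa L^4T^{-3}$, and we express $\kappa$ through Siegel--Veech constants.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

\subsection*{Counting saddle connections}

By a \emph{flat surface} $S$ we mean a closed Riemann surface with the metric of an Abelian differential, or of a quadratic differential with at most simple poles. It carries a finite nonempty set $\Sigma$ of \emph{singular points}, which contains all zeroes and poles. A \emph{saddle connection} is a straight segment $\gamma$ meeting $\Sigma$ exactly at its ends. We do not orient saddle connections, so the holonomy vector $v_\gamma\in\R^2$ is defined up to sign. Let $N(S,L)$ be the number of saddle connections of length at most $L$, and let $\ell(S)$ be the length of the shortest one.

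By~\cite{EMi,EMM}, the closure of a $GL^+(2,\R)$-orbit in a stratum is an \emph{affine invariant submanifold} $\cM$: in period coordinates it is given by real linear equations. The surfaces of area one in $\cM$ carry a natural ergodic $\SL$-invariant probability measure $\mu$. For a connected component of a stratum this is the Masur--Veech measure. The complex dimension of $\cM$ is at least two, and it equals two exactly when $\cM$ is a closed orbit.

The \emph{Siegel--Veech transform} of a bounded measurable function $f$ with compact support in $\R^2$ is
$$
\hat f(S)=\frac12\sum_\gamma\big(f(v_\gamma)+f(-v_\gamma)\big).
$$
For the indicator function of a disc one gets $N(S,L)$. The transform turns counting problems on a single surface into ergodic averages on $\cM$. Counting $k$-tuples of saddle connections in this way requires a finite $k$-th moment, so one wants to know for which $p$ the function $\hat f$ lies in $L^p(\mu)$.

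\subsection*{Known moments}

Veech~\cite{V} proved that $\hat f$ is integrable and computed its mean. The estimates of Eskin and Masur~\cite{EM} give $\hat f\in L^p$ for $p<2$. Athreya, Cheung and Masur~\cite{ACM} proved that $\hat f\in L^2$ for Masur--Veech measures, and Athreya, Fairchild and Masur~\cite{AFM} used this to count pairs of saddle connections. The best result we know of is that $\hat f\in L^p$ for \emph{some} $p>2$. Bonnafoux~\cite{B} proves this for all affine invariant submanifolds, following the strategy of~\cite{ACM}.

A torus with two marked points is the same as an affine lattice. In that homogeneous setting the critical exponent is known to be $3$; see~\cite{EMV}. To our knowledge it had not been determined for any stratum of genus at least two.

\section{Plan of the paper and statements of results}

We show that the critical exponent is $3$ for every $\cM$ other than a closed orbit. The guiding idea comes from the descriptions of the principal boundary by Eskin, Masur and Zorich~\cite{EMZ} and by Masur and Zorich~\cite{MZ}. On a typical surface near a cusp the short saddle connections form a single parallel collection, and one should study the components of its complement.

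\subsection{Thin cylinders}

All cylinders in this paper are open and maximal. The simplest case already shows where the exponent comes from.

\begin{Example}
\label{ex:torus}
Consider a torus of area one with two marked points. For small $w$, its shortest closed geodesic has length in $[w,w+dw]$ with probability $\frac6\pi w\,dw$. The two parallel closed saddle connections cut the torus into two cylinders. One of these has height in $[h,h+dh]$ with conditional probability $2w\,dh$. It is crossed by about $2\sqrt{L^2-h^2}/w$ saddle connections of length at most $L$. The tori for which this quantity exceeds a large number $T$ have measure
$$
\frac{12}{\pi}\int_0^L\frac13\bigg(\frac{2\sqrt{L^2-h^2}}{T}\bigg)^3dh=\frac{6L^4}{T^3}.
$$
\end{Example}

In higher genus, saddle connections can also accumulate in small subsurfaces of complicated topology. Our first theorem says that this never gives a worse exponent.

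\begin{Theorem}
\label{th:upper}
For every affine invariant submanifold $\cM$ and all $L,\delta>0$ there is a constant $C$ such that
$$
\mu\{S: N(S,L)>T\}\le C\,T^{-3+\delta}\qquad\text{for all } T\ge1.
$$
\end{Theorem}

For an open set $\Omega\subset\R^2$ let $N_\Omega(S)$ be the number of saddle connections $\gamma$ such that $v_\gamma$ or $-v_\gamma$ lies in $\Omega$.

\begin{Theorem}
\label{th:lower}
Suppose that $\cM$ is not a closed orbit. For every nonempty bounded open set $\Omega$ there is $c>0$ such that
$$
\mu\{S:N_\Omega(S)>T\}\ge c\,T^{-3}\qquad\text{for all large } T.
$$
\end{Theorem}

These theorems are proved in sections~\ref{s:upper} and~\ref{s:lower} respectively.

\subsection{Complexes and pieces}

A \emph{triangle} on $S$ is an open Euclidean triangle without singular points whose sides are saddle connections.

\begin{Definition}
A \emph{complex} is a closed subset of $S$ which is a union of saddle connections with disjoint interiors and of triangles bounded by them. Its \emph{boundary edges} are the saddle connections contained in its frontier.

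A \emph{piece} is a nonempty union $Z$ of connected components of $S\setminus\Gamma$, where $\Gamma$ is a nonempty collection of parallel saddle connections. The \emph{width} of $Z$ is the length of the longest element of $\Gamma$ on the boundary of $Z$.
\end{Definition}

The following estimate, proved in section~\ref{s:directions}, locates the saddle connections of a surface which has many of them.

\begin{Proposition}
\label{pr:cover}
Let $Y\ne S$ be a complex, possibly empty. Let $\ell_Y$ be the length of the shortest saddle connection not contained in $Y$, and let $A_Y$ be the smallest area of a component of $S\setminus Y$. Let $L,\delta>0$ and $0<\varphi<1$. The directions of the saddle connections of length at most $L$ which are not contained in $Y$ can be covered by at most
$$
C\varphi^{-\delta}\bigg(\frac{L}{\ell_Y}+\frac{L^2}{A_Y}\bigg)
$$
arcs of length $\varphi$. The constant $C$ depends only on $\delta$ and on the stratum.
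\end{Proposition}

Ignoring small powers of $T$, we use it as follows. Outside a negligible set, a surface with $N(S,L)>T$ has a piece whose width and area are both at most $1/T$. The condition on the width costs $T^{-2}$ in measure, and the condition on the area costs a further $T^{-1}$.

\subsection{Cylinders in configurations of \^homologous saddle connections}
\label{ss:kinds}

In this subsection $\cM$ is a connected component of a stratum, of complex dimension $d\ge3$. For Abelian differentials marked points are allowed. For quadratic differentials, which are assumed not to be squares, $\Sigma$ is the set of zeroes and poles. The assumption $d\ge3$ excludes only $\cH(0)$ and $\cQ(-1^4)$.

Two saddle connections of a quadratic differential are called \emph{\^homologous} in~\cite{MZ} if the anti-invariant cycles which they define on the canonical double cover are homologous. We need the following part of the classification; see Proposition~4, Lemma~2.6, Theorems~2 and~3, and Section~4 of~\cite{MZ}.

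\begin{NNTheorem}[Masur--Zorich]
Almost every quadratic differential in $\cM$ has the following properties. Parallel saddle connections are \^homologous, and their lengths are equal or in ratio $2:1$. Each boundary circle of a cylinder consists of one saddle connection or of two of the same length. Two boundary segments of a cylinder are glued to each other only if together they form one of its boundary circles.
\end{NNTheorem}

In the last situation we call the circle \emph{folded}; its two singular points are then simple poles. Since $d\ge3$, at most one circle of a cylinder is folded. On almost every Abelian differential in $\cM$, parallel saddle connections are homologous, each boundary circle of a cylinder is a single saddle connection, and the two circles are not glued together~\cite{EMZ}.

\begin{Definition}
Suppose that the boundary circles of a cylinder consist of $m'$ and $m''$ segments. The cylinder is of \emph{kind $*$} if $m'=m''=2$ and one circle is folded. Otherwise it is of \emph{kind} $m'm''\in\{1,2,4\}$. The \emph{Siegel--Veech constant} $c_j$ is defined by the requirement that the mean number of cylinders of kind $j$ and circumference at most $W$ is $c_j\pi W^2$.
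\end{Definition}

The $c_j$ are integer combinations of the Siegel--Veech constants of configurations, which are expressed through volumes of strata in~\cite{EMZ,G}. The constant $c_{area}$ is defined in the same way, counting all cylinders with their areas as weights.

\begin{Theorem}
\label{th:tail}
Let $\cM$ be a component of a stratum as above, and fix $L>0$. As $T\to\infty$,
$$
\mu\{S:N(S,L)>T\}=\kappa\,L^4\,T^{-3}+O\big(T^{-3-1/60}\big).
$$
For Abelian differentials
$$
\kappa=\pi^2(d-1)(d-2)\,c_{area}.
$$
For quadratic differentials
$$
\kappa=\pi^2(d-2)\,(c_1+8c_2+64c_4+\lambda c_*),
$$
where, with $x_+=\max(x,0)$,
$$
\lambda=\frac{16}{3\pi}\int_0^1\Big(4\sqrt{1-h^2}+\sqrt{(1-4h^2)_+}\Big)^3dh .
$$
\end{Theorem}

The proof occupies section~\ref{s:tail}. For $\cH(0,0)$ one has $d=3$ and $c_{area}=3/\pi^2$, so $\kappa=6$, in agreement with example~\ref{ex:torus}.

\subsection*{Main Theorem}

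The tail estimates answer the question raised in the introduction.

\begin{MainTheorem}
Let $\cM$ be an affine invariant submanifold, and let $f$ be a bounded measurable function with compact support. Then $\hat f\in L^p(\mu)$ for every $p<3$.

If $\cM$ is a closed orbit, then $\hat f$ is bounded. Otherwise $\hat f\notin L^3(\mu)$ whenever $f$ is nonnegative and bounded away from zero on some nonempty open set.
\end{MainTheorem}

\begin{proof}
We have $|\hat f|\le\sup|f|\cdot N(\cdot,L)$ for some $L$, so the first claim follows from theorem~\ref{th:upper}. The last claim follows from theorem~\ref{th:lower}. The case of a closed orbit is known. There the cross products of nonparallel holonomy vectors are bounded away from zero~\cite{SW}. Hence the distinct directions of saddle connections of length at most $L$ are uniformly separated, and $N(\cdot,L)$ is bounded.
\end{proof}

\subsection*{Appendix. Long saddle connections}

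Two applications to counting are proved in the appendix. By~\cite{EM} there is a constant $c_\cM$ such that $N(S,L)/L^2\to\pi c_\cM$ for almost every $S$ as $L\to\infty$.

\begin{Corollary}
\label{cor:Lp}
This convergence holds in $L^p(\mu)$ for every $1\le p<3$.
\end{Corollary}

On almost every surface the number of \emph{pairs} of saddle connections with bounded cross product grows quadratically~\cite{AFM,B}. For triples the situation is different. Fix $A>0$, and let $N_3(S,R)$ be the number of ordered triples of saddle connections of length at most $R$ whose holonomy vectors satisfy $|v_i\wedge v_j|\le A$ for all $i,j$.

\begin{Corollary}
\label{cor:triples}
A flat surface satisfies $N_3(S,R)=O(R^2)$ if and only if its orbit is closed, that is, if and only if it is a Veech surface.
\end{Corollary}

\subsection*{Comments and an open problem}

Complexes go back to Kerckhoff, Masur and Smillie~\cite{KMS}. The system of inequalities in section~\ref{s:directions} is a discrete form of the one in~\cite{EM}. We modify it by working relative to $Y$ and by discarding the directions which carry no saddle connection of length at most $L$. All upper bounds for measures rest on a theorem of Dozier~\cite{D}, recalled below.

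For affine invariant submanifolds other than strata we obtain the sharp exponent but not the asymptotics of the tail. We do not know whether theorem~\ref{th:upper} always holds with $\delta=0$.

\section{Preliminaries on complexes and on short saddle connections}
\label{s:prelim}

Some results which we quote are stated in the literature for Abelian differentials without marked points. They apply in our setting, because every flat surface has a canonical finite cover which has trivial linear holonomy, is unramified outside $\Sigma$, and has a zero at every point over $\Sigma$. Saddle connections lift to saddle connections with the same holonomy vectors.

Any collection of saddle connections with disjoint interiors extends to a triangulation of $S$ with vertex set $\Sigma$. Let $D$ be the total number of edges and triangles in such a triangulation. It depends only on the stratum. It bounds the number of saddle connections in one direction, the number of components of their complement, and the number of disjoint cylinders.

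If two distinct cylinders intersect, then the circumference of each is at least the height of the other. Therefore
\begin{equation}
\label{eq:tall}
\text{at most $D$ cylinders on $S$ have height greater than circumference.}
\end{equation}

\begin{Lemma}
\label{lm:edge}
Let $K$ be a complex whose boundary edges have length at most $b$, and let $U$ be a component of $S\setminus K$. Suppose that $U\setminus\Sigma$ contains an open straight segment $\sigma$ of length at most $b$ with both ends in $K\cup\Sigma$. Then either $U$ is a triangle, or $U$ contains the interior of a saddle connection of length at most $3b$.
\end{Lemma}

\begin{proof}
Suppose first that $U$ has a corner of angle less than $\pi$, with vertex $P$ and sides $e,e'$. Let $\Delta_t$ be the Euclidean triangle spanned by $te$ and $te'$, where $0<t\le1$. Develop it into $S$, starting from the corner. Increase $t$ until a singular point appears in the interior of the side opposite to $P$, or until $t=1$. A boundary edge of $K$ meeting the interior of $\Delta_t$ would have to cross $e$ or $e'$, or to issue from $P$ inside the corner. Neither is possible, so the interior of $\Delta_t$ maps into $U$.

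If a singular point has appeared, the segment joining it to $P$ is the required saddle connection. Otherwise the third side of $\Delta_1$ is a saddle connection of length at most $2b$. Either its interior lies in $U$, or it is a boundary edge and $U$ is the triangle $\Delta_1$.

Now suppose that all corners have angle at least $\pi$. Let $\tilde U$ be the metric completion of the universal cover of $U\setminus\Sigma$. It consists of Euclidean triangles glued along a tree, so it is a CAT(0) space. Each component of its boundary is a point or a local geodesic, and hence is convex. Lift $\sigma$, and prolong it along boundary edges to a path of length at most $3b$ between two vertices. The geodesic between these vertices is a chain of saddle connections. If this chain lay in the boundary, then both ends of $\sigma$ would lie in one boundary component. By convexity so would $\sigma$, which is false. Thus some saddle connection of the chain has its interior in $U$.
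\end{proof}

\begin{Lemma}
\label{lm:piece}
Let $Z$ be a piece of area at most $r^2$ and of width between $r/4$ and $r$.
\begin{enumerate}
\item The surface $S$ has two nonparallel saddle connections of length at most $10r$.
\item The piece $Z$ has a triangulation with edges of length at most $2\cdot3^Dr^2/\ell(S)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $U$ be a region bounded by saddle connections, and let $e$ be one of them. Consider the trajectories which enter $U$ perpendicularly from one side of $e$. Until they reach $\partial U\cup\Sigma$ they cover each point at most twice. So one of them reaches $\partial U\cup\Sigma$ within distance $2\area(U)/|e|$.

Apply this to the longest boundary edge $e$ of $Z$. We get a segment of length at most $8r$, which we prolong along boundary edges to a path of length at most $10r$ between singular points. The development of this path has a nonzero displacement perpendicular to $e$. The geodesic in $\tilde U$ with the same ends therefore contains a saddle connection not parallel to $e$. This proves (1).

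For (2) start with the complex $S\setminus Z$, and put $b=2r^2/\ell(S)\ge r$. By the first paragraph, every region in $Z$ bounded by saddle connections contains a segment as in lemma~\ref{lm:edge} of length at most $b$. As long as some complementary component is not a triangle, that lemma lets us add a saddle connection to the complex. The bound on the lengths is multiplied by three at each step, and there are at most $D$ steps.
\end{proof}

Saddle connections on $S\in\cM$ are called \emph{independent} if their periods are linearly independent functions on the tangent space of $\cM$. Since $\cM$ is defined by real equations, two nonparallel saddle connections are independent.

\begin{NNTheorem}[Dozier~\cite{D}]
For every $\cM$ and $k$ there is a constant $C$ with the following property. The set of surfaces having $k$ independent saddle connections of lengths at most $\eps_1,\dots,\eps_k$ has $\mu$-measure at most $C\eps_1^2\cdots\eps_k^2$.
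\end{NNTheorem}

We use this for $k=2,3$ and small $\eps_i$. For strata, bounds of this type go back to Masur and Smillie~\cite{MS}. From now on, implied constants in estimates of measures may depend on $\cM$, $L$ and the small exponents $\delta,\eta$.

\begin{Lemma}
\label{lm:angle}
The set of surfaces having two nonparallel saddle connections of length at most $L$ at an angle at most $\varphi$ has measure $O(\varphi)$.
\end{Lemma}

\begin{proof}
Both directions lie in one of $O(1/\varphi)$ fixed arcs of length $2\varphi$. For each arc, some element of $\SL$ sends all vectors of length at most $L$ with direction in this arc to vectors of length $O(\sqrt\varphi)$. By invariance of $\mu$ and Dozier's theorem, each arc contributes $O(\varphi^2)$.
\end{proof}

Finally we recall the Siegel--Veech formula~\cite{V}. For any measurable $\SL$-invariant class of cylinders, the mean number of those with core holonomy in a given symmetric subset of $\R^2$ is a finite constant times the area of the subset.

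\section{Directions of saddle connections leaving a complex}
\label{s:directions}

In this section we prove proposition~\ref{pr:cover}. Fix $S$ and $Y$, and write $A=A_Y$.

The \emph{complexity} of a complex is the largest total number of edges and triangles in a decomposition of it. This number is at most $D$. Call a complex $K$ of complexity $i$ \emph{admissible} if
$$
K\not\subset Y\qquad\text{and}\qquad \area(K)\le2^{\,i-D-1}A .
$$
A single saddle connection not contained in $Y$ is admissible. For $G\in\SL$ let $|\partial K|_G$ be the length of the longest boundary edge of $K$ on the surface $GS$. Put
$$
\alpha_i(G)=\max\big\{\,|\partial K|_G^{-1}: K\text{ admissible of complexity }i\,\big\},
$$
with $\alpha_i=0$ if there is no such $K$.

An admissible complex has a boundary edge not contained in $Y$. Otherwise it would contain a whole component of $S\setminus Y$, whereas its area is at most $A/2$. Hence
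\begin{equation}
\label{eq:start}
\alpha_i(\mathrm{Id})\le1/\ell_Y .
\end{equation}

\begin{Lemma}
\label{lm:two}
Let $K_1\ne K_2$ be admissible complexes of complexity $i$ with $|\partial K_1|_G\le b$ and $|\partial K_2|_G\le b$. If $b^2\le2^{-D}A$, then $\alpha_j(G)\ge1/(3b)$ for some $j>i$.
\end{Lemma}

\begin{proof}
We work on $GS$. We may assume that $K_2\not\subset K_1$, so that $K_2$ meets a component $U$ of the complement of $K_1$. If no boundary edge of $K_2$ meets $U$, then $U\subset K_2$, and we add $U$ to $K_1$. Otherwise lemma~\ref{lm:edge} applies. We then add to $K_1$ either a saddle connection of length at most $3b$, or the triangle $U$, whose area is at most $b^2$.

In each case the complexity increases, and the area increases by at most $2^{\,i-D-1}A$. The new complex is therefore admissible. Its boundary edges have length at most $3b$.
\end{proof}

\subsection*{The tree of directions}

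It suffices to treat vectors $(x,y)$ with slope $x/y\in[-1,1]$; for the others rotate $S$ by $\pi/2$. Fix a large integer $E$. Divide $[-1,1]$ into $E^{2n}$ equal closed intervals, called the intervals of \emph{level} $n$. Each of them contains $E^2$ intervals of the next level, its \emph{children}. To an interval $I$ of level $n$ with center $u$ we assign the map
$$
G_I(x,y)=\big(E^n(x-uy),\,E^{-n}y\big).
$$
We write $\alpha_i(I)$ and $|\partial K|_I$ for $\alpha_i(G_I)$ and $|\partial K|_{G_I}$. Sums over $J$ run over the children of $I$.

The maps $G_JG_I^{-1}$ are exactly the maps assigned to the intervals of level one. They and their inverses have norm at most $2E$. Moreover, there is an absolute constant $C_0$ such that
\begin{equation}
\label{eq:vector}
\sum_J\frac1{|G_Jv|}\le\frac{C_0E\log E}{|G_Iv|}\qquad\text{for all } v\ne0 .
\end{equation}
To see this, let $G_Iv=(x,y)$ be a unit vector. If $|y|\le1/2$, then each term is at most $3/E$. If $|y|>1/2$, then $|G_Jv|\ge\frac12\max(E|x/y-u|,1/E)$, where $u$ runs over $E^2$ points spaced $2/E^2$ apart. This gives a harmonic sum.

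\begin{Lemma}
\label{lm:drift}
Let $\alpha=\sum_{i=1}^D(48E^5)^i\alpha_i$. If $E$ is large enough in terms of $\delta$, then there is $C_1=C_1(E,D)$ such that for every $I$
$$
\sum_J\alpha(J)\le E^{1+\delta}\alpha(I)+
\begin{cases}
C_1A^{-1/2}&\text{if }\alpha(I)<C_1A^{-1/2},\\
0&\text{otherwise.}
\end{cases}
$$
\end{Lemma}

\begin{proof}
Fix $i$ with $\alpha_i\neq0$. Let $K$ realize $\alpha_i(I)$, and let $K_J$ realize $\alpha_i(J)$. If $K_J=K$ for all $J$, we apply~\eqref{eq:vector} to the longest boundary edge of $K$ on $G_IS$ and get
$$
\sum_J\alpha_i(J)\le C_0E\log E\cdot\alpha_i(I).
$$

Suppose that $K_J\ne K$ for some $J$. Then
$$
|\partial K_J|_I\le2E\,|\partial K_J|_J\le2E\,|\partial K|_J\le4E^2|\partial K|_I .
$$
Apply lemma~\ref{lm:two} with $b=4E^2/\alpha_i(I)$. Either $\alpha_i(I)\le4E^22^{D/2}A^{-1/2}$, or $\alpha_i(I)\le12E^2\alpha_j(I)$ for some $j>i$. We combine this with the trivial bound $\sum_J\alpha_i(J)\le2E^3\alpha_i(I)$. In all cases
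$$
\sum_J\alpha_i(J)\le C_0E\log E\cdot\alpha_i(I)+24E^5\sum_{j>i}\alpha_j(I)+8E^52^{D/2}A^{-1/2}.
$$
Multiplying by $(48E^5)^i$ and summing over $i$ we obtain
$$
\sum_J\alpha(J)\le(C_0E\log E+1)\,\alpha(I)+C_1A^{-1/2}.
$$
It remains to choose $E$ so that $C_0E\log E+2\le E^{1+\delta}$.
\end{proof}

\begin{proof}[Proof of proposition~\ref{pr:cover}]
Call an interval \emph{occupied} if it contains the slope of a saddle connection of length at most $L$ not contained in $Y$. The parent of an occupied interval is occupied. If $I$ is occupied and has level $n$, then the corresponding saddle connection has length at most $2LE^{-n}$ on $G_IS$. Thus
\begin{equation}
\label{eq:occupied}
\alpha(I)\ge\alpha_1(I)\ge E^n/(2L).
\end{equation}

Let $s_n$ be the sum of $\alpha(I)$ over the occupied intervals of level $n$. By~\eqref{eq:occupied}, the additive term in lemma~\ref{lm:drift} can occur for such an interval only if $E^n<2C_1LA^{-1/2}$. For these $n$ we have
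$$
s_{n+1}\le E^{1+\delta}s_n+C_1A^{-1/2}E^{2n},
$$
and for all other $n$ we have $s_{n+1}\le E^{1+\delta}s_n$. Using~\eqref{eq:start} we conclude that
$$
E^{-(1+\delta)n}s_n\le s_0+C_1A^{-1/2}\sum_{\substack{m\ge0\\E^m<2C_1LA^{-1/2}}}E^m\le C\Big(\frac1{\ell_Y}+\frac LA\Big).
$$
By~\eqref{eq:occupied} again, the number of occupied intervals of level $n$ is at most
$$
2LE^{-n}s_n\le2CE^{\delta n}\Big(\frac L{\ell_Y}+\frac{L^2}A\Big).
$$
Take the least $n$ with $2E^{-2n}\le\varphi$.
\end{proof}

\section{Pieces of small area: the upper bound}
\label{s:upper}

We first pass from directions to saddle connections.

\begin{Lemma}
\label{lm:outside}
Fix $0<\eta<1$, and for large $T$ put $\eps=T^{-1+\eta}$. There is a set $\cB_T$ of measure $O(\eps^4)$ such that every $S\notin\cB_T$ of area one has the following properties.
\begin{enumerate}
\item All saddle connections of length at most $\eps$ are parallel.
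\item Let $\Gamma$ be a possibly empty collection of parallel saddle connections containing all those of length at most $\eps$. Let $Z$ be the union of the components of $S\setminus\Gamma$ of area at most $\eps$. Then all but $O(T^{1-\eta/2})$ of the saddle connections of length at most $L$ are contained in the closure of $Z$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $\cB_T$ consist of the surfaces which violate (1), together with the surfaces of lemma~\ref{lm:angle} for $\varphi=T^{-4}$. Its measure is $O(\eps^4+T^{-4})=O(\eps^4)$.

Let $S\notin\cB_T$ and $Y=\Gamma\cup Z$. The area of $Y$ is at most $D\eps<1$. By construction $\ell_Y>\eps$ and $A_Y>\eps$. Apply proposition~\ref{pr:cover} with $\varphi=T^{-4}$ and $\delta=\eta/8$. It gives $O(T^{\eta/2}/\eps)=O(T^{1-\eta/2})$ arcs. Each arc contains at most one direction of a saddle connection of length at most $L$, and so accounts for at most $D$ saddle connections. A saddle connection contained in $Y$ lies in the closure of $Z$ or is one of the at most $D$ elements of $\Gamma$.
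\end{proof}

A piece of width and area about $\eps$ can be a cylinder of height about one. Then all short saddle connections may be parallel, and Dozier's theorem gives only $O(\eps^2)$. To gain the missing factor we stretch the piece to width $\sqrt\eps$.

Let $\cP$ be a measurable $\SL$-invariant class of pieces. Denote by $\cE(r)$ the set of surfaces having a piece in $\cP$ of area at most $r^2$ and of width between $r/4$ and $r$.

\begin{Lemma}
\label{lm:stretch}
Suppose that
\begin{equation}
\label{eq:beta}
\int_{\cE(r)}\frac r{\ell(S)}\,d\mu=O(r^\beta)\qquad\text{as } r\to0.
\end{equation}
Then for every $0<\delta<1$ the set of surfaces having a piece in $\cP$ of area and width at most $\eps$ has measure $O(\eps^{1+\beta/2-\delta})$.
\end{Lemma}

\begin{proof}
Put $r=\sqrt\eps$. For $j\ge0$ put $w_j=2^{-j}\eps$ and $k_j=r/w_j=2^j\eps^{-1/2}$. Let $X_j$ be the set of surfaces having a piece in $\cP$ of area at most $\eps$ and width in $(w_j/2,w_j]$, whose boundary makes an angle at most $\pi/4$ with the horizontal. By rotation invariance the measure to be estimated is at most $2\sum_j\mu(X_j)$.

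The matrix $\diag(k_j,1/k_j)$ takes such a piece to one of width in $[r/4,r]$, whose boundary is within angle $k_j^{-2}$ of the horizontal. So $\mu(X_j)$ is at most the measure of the set of $S\in\cE(r)$ having a saddle connection of length at most $r$ within angle $k_j^{-2}$ of the horizontal.

The set $\cE(r)$ and the function $\ell$ are rotation invariant, so we may average over rotations. Apply proposition~\ref{pr:cover} to $S\in\cE(r)$ with empty $Y$, with $r$ in place of $L$, and with $\varphi=k_j^{-2}$. Since $r^2\le1\le r/\ell(S)$, the proportion of rotations which bring a saddle connection of length at most $r$ within angle $k_j^{-2}$ of the horizontal is $O\big(k_j^{-2+2\delta}\,r/\ell(S)\big)$. By~\eqref{eq:beta},
$$
\mu(X_j)=O\big(k_j^{-2+2\delta}r^\beta\big)=O\big(4^{-j(1-\delta)}\eps^{1+\beta/2-\delta}\big).
$$
Summing over $j$ proves the lemma.
\end{proof}

Every $S\in\cE(r)$ has two nonparallel saddle connections of length at most $10r$, by lemma~\ref{lm:piece}. One of them is not parallel to the shortest saddle connection. By Dozier's theorem, the part of $\cE(r)$ where $\ell\le xr$ has measure $O(x^2r^4)$. A dyadic decomposition in $\ell$ now gives, for any class $\cP$,
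\begin{equation}
\label{eq:dyadic}
\int_{\cE(r)\cap\{\ell\le xr\}}\frac r{\ell(S)}\,d\mu=O(xr^4),\qquad 0<x\le1 .
\end{equation}

\begin{proof}[Proof of theorem~\ref{th:upper}]
Use lemma~\ref{lm:outside}, taking for $\Gamma$ the saddle connections of length at most $\eps$. If $T$ is large, $S\notin\cB_T$ and $N(S,L)>T$, then $Z$ is nonempty. So $S$ has a piece of area and width at most $\eps$. By~\eqref{eq:dyadic} with $x=1$, the class of all pieces satisfies~\eqref{eq:beta} with $\beta=4$. Lemma~\ref{lm:stretch} gives
$$
\mu\{N(\cdot,L)>T\}=O(\eps^4+\eps^{3-\eta})=O\big(T^{-(1-\eta)(3-\eta)}\big).
$$
Since $\eta$ is arbitrarily small, the theorem follows.
\end{proof}

\section{Cylinders of small area: the lower bound}
\label{s:lower}

In this section $\dim\cM\ge3$. Passing to the canonical double cover if necessary, we assume that $\cM$ consists of Abelian differentials. Let $\tilde\cM$ be the orbifold universal cover of its locus of area one. Free homotopy classes of curves in $S\setminus\Sigma$ can be followed along $\tilde\cM$. For such a class $\gamma$ let $a_\gamma(S)$ be the area of the cylinder whose core curve represents $\gamma$. If there is no such cylinder, put $a_\gamma(S)=0$.

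\begin{Lemma}
\label{lm:lipschitz}
The function $a_\gamma$ is locally Lipschitz on $\tilde\cM$.
\end{Lemma}

\begin{proof}
Work in a small chart with a fixed triangulation. Two surfaces $S,S'$ at distance $\xi$ are related by a piecewise affine homeomorphism with derivative $\mathrm{Id}+O(\xi)$. Suppose that $\gamma$ is the core of a cylinder of height $h$ on $S$. Its circumference is the length of the period of $\gamma$. It is bounded above and below on the chart, and so $h$ is bounded.

Let $y\in(0,h)$ be the height function on this cylinder. Let $y'$ be the coordinate on $S'$ perpendicular to the period of $\gamma$ on $S'$. It pulls back to a single-valued function on the cylinder, with $dy'-dy=O(\xi)$. After adding a constant, $y'-y=O(\xi)$. The level curves of $y'$ with levels in $(C\xi,h-C\xi)$ are therefore closed geodesics on $S'$ in the class $\gamma$. So the height on $S'$ is at least $h-O(\xi)$. By symmetry the height, extended by zero, is Lipschitz, and so is the area.
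\end{proof}

\begin{Lemma}
\label{lm:dies}
There is a class $\gamma$ such that $a_\gamma$ is positive somewhere and vanishes on a nonempty open subset of $\tilde\cM$.
\end{Lemma}

\begin{proof}
We use the following result of Wright~\cite[Section 8]{W}. There is a surface $S_0\in\cM$, decomposed into horizontal cylinders $C_1,\dots,C_k$, and a linear space of vectors $t\in\R^k$, of dimension at least $\frac12\dim\cM$ and containing $(1,\dots,1)$, such that applying the shear $\left(\begin{smallmatrix}1&st_i\\0&1\end{smallmatrix}\right)$ to each $C_i$ gives a surface $S_s\in\cM$ for every $s\in\R$.

Since $\dim\cM\ge3$, we can choose $t$ with unequal entries. Then some horizontal saddle connection $\sigma$ lies between two cylinders with different values of $t_i$. Some closed regular geodesic $\gamma$ crosses $\sigma$. Indeed, directions of closed geodesics are dense~\cite{Ma}. Take closed geodesics whose directions tend to a direction without saddle connections. They accumulate on an infinite half-leaf in that direction, and this half-leaf is dense, so it crosses $\sigma$.

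Let $h_i$ and $w_i$ be the height and circumference of $C_i$, and suppose that $\gamma$ crosses $C_i$ exactly $n_i$ times. Subtract a constant from all the $t_i$ so that $\sum n_ih_it_i=0$. The period of $\gamma$ on $S_s$ is then independent of $s$, while $n_it_i\ne0$ for some $i$.

Let $\tau_s$ be the product of the Dehn twists in the $C_i$ with exponents $\lfloor st_ih_i/w_i\rfloor$. Changing the marking by $\tau_s$ brings all the $S_s$ into a fixed compact set of marked flat surfaces. The images of $\gamma$ under these changes run through infinitely many homotopy classes, because $\gamma$ crosses a curve whose twist exponent is unbounded. On the other hand, on a compact set of marked flat surfaces only finitely many classes are cores of cylinders of bounded circumference. Apply this to a compact neighborhood of our compact set. It follows that $a_\gamma$ vanishes near $S_s$ for some $s$. Finally, $a_\gamma(S_0)>0$.
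\end{proof}

\begin{proof}[Proof of theorem~\ref{th:lower}]
Take $\gamma$ as in lemma~\ref{lm:dies}. Choose a smoothly embedded compact tube $[0,1]\times B$ of full dimension in $\tilde\cM$, such that $a_\gamma$ vanishes on one end and is positive on the other. Let $a$ be small. By lemma~\ref{lm:lipschitz}, on each segment $[0,1]\times\{b\}$ the condition $a/2<a_\gamma\le a$ holds on a set of length at least a constant times $a$.

The tube projects to $\cM$ with bounded multiplicity, and the period of $\gamma$ is bounded on it by some $W$. Hence the mean number of cylinders with area in $(a/2,a]$ and circumference at most $W$ is at least a constant times $a$. The class of cylinders with area in $(a/2,a]$ is $\SL$-invariant, so its Siegel--Veech constant is at least a constant times $a$.

Choose a disc in $\Omega$ with center $v\ne0$ and radius $\rho$. Consider the cylinders of this class whose circumference $w$ lies in $[4a/\rho,8a/\rho]$ and whose direction is within angle $\rho/(4|v|)$ of $v$. By the Siegel--Veech formula their mean number is at least a constant times $a^3$. Their heights $h$ lie in $[\rho/16,\rho/4]$. By~\eqref{eq:tall}, for small $a$ a surface has at most $D$ of them. Thus the surfaces having such a cylinder have measure at least a constant times $a^3$.

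Fix a singular point on each boundary circle of such a cylinder. The holonomy vectors of the saddle connections joining these points inside the cylinder form a progression with step $w$, on a line which is parallel to the core and at distance $h$ from the origin. This line passes within $\rho/2$ of $v$. Hence
$$
N_\Omega\ge\rho/w-1\ge\rho^2/(8a)-1.
$$
Taking $a=\rho^2/(16T)$ completes the proof.
\end{proof}

\section{Strata: asymptotics of the tail}
\label{s:tail}

Now $\cM$ is a component of a stratum as in section~\ref{ss:kinds}. We discard the null set where the properties listed there fail. Call a piece \emph{complicated} if it is a union of components of the complement of \emph{all} saddle connections in some direction, and is not a single cylinder.

\begin{Lemma}
\label{lm:complicated}
The set of surfaces having a complicated piece of area and width at most $\eps$ has measure $O(\eps^{22/7})$.
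\end{Lemma}

\begin{proof}
We claim that any triangulation of a complicated piece has three independent edges. Assume that the boundary is horizontal. If the piece contains two cylinders, take a boundary edge and an edge crossing each cylinder. These are independent, since in a stratum each cylinder can be sheared separately.

Otherwise some component $U$ is not a cylinder. In a stratum, the linear relations between periods come from homology and so are defined over $\mathbb Q$. If $U$ had no three independent edges, all its edges would be rational combinations of a horizontal edge and one other edge. Their vertical components would then lie in $c\Z$ for some $c>0$. Measure the height $y$ in each triangle from a vertex. The distance from $y$ to $c\Z$ would be a well-defined function on $U$, and its level sets would be finite unions of horizontal segments. So every horizontal leaf in $U$ would be closed or a saddle connection. As $U$ contains no horizontal saddle connection, it would be a cylinder. This proves the claim.

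Let $\cP$ be the class of complicated pieces. By~\eqref{eq:dyadic}, the part of $\cE(r)$ where $\ell\le r^{4/3}$ contributes $O(r^{13/3})$ to the integral in~\eqref{eq:beta}. On the remaining part, lemma~\ref{lm:piece} gives two independent saddle connections of length $O(r)$, and a triangulation of the piece with edges of length $O(r^{2/3})$. By the claim, one of these edges is independent of the first two saddle connections. By Dozier's theorem this part has measure $O(r^{16/3})$. The integrand is at most $r^{-1/3}$ on it. Thus~\eqref{eq:beta} holds with $\beta=13/3$. Since $1+\beta/2=19/6>22/7$, lemma~\ref{lm:stretch} finishes the proof.
\end{proof}

Put
$$
F_m(h)=2m\sqrt{(L^2-h^2)_+}\quad(m=1,2,4),\qquad
F_*(h)=F_4(h)+2\sqrt{(L^2-4h^2)_+}\,.
$$

\begin{Lemma}
\label{lm:count}
The closure of a cylinder of kind $j$, circumference $w$ and height $h$ contains $F_j(h)/w+O(1)$ saddle connections of length at most $L$.
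\end{Lemma}

\begin{proof}
Let the cylinder be horizontal. At most four saddle connections lie on its boundary. Those which cross it once form $m'm''$ families, one for each choice of a singular point on each circle. In a family the horizontal components form a progression with step $w$. This gives $F_{m'm''}(h)/w+O(1)$ saddle connections.

Any other saddle connection in the closure passes through a folded circle and crosses the cylinder exactly twice. Represent the cylinder as $(\R/w\Z)\times(0,h)$, with the fold $(x,h)\sim(-x,h)$. The poles are at $x\in\frac w2\Z$. Let the singular points of the bottom circle be $x_0+\frac wm\Z$, where $m=1$ or $2$. Unfold by the half-turn about $(0,h)$. An oriented trajectory of the required type becomes a segment from $(x_0+iw/m,\,0)$ to $(-x_0+kw/m,\,2h)$, with $0\le i<m$ and $k\in\Z$. It meets the fold at $x=(i+k)w/(2m)$.

For $m=1$ this point is always a pole, so we get no saddle connections. For $m=2$ it is a regular point exactly when $i+k$ is odd. We then get two progressions with step $w$, in which every unoriented saddle connection appears twice. This accounts for the second term of $F_*$.
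\end{proof}

For Abelian differentials the next lemma is due to Vorobets~\cite{Vo}; see~\cite{BG,G} for versions with prescribed configurations. We include the scaling argument.

\begin{Lemma}
\label{lm:density}
The mean number of cylinders of kind $j$ with circumference in $[w,w+dw]$ and area in $[a,a+da]\subset(0,1)$ is
$$
2\pi c_j\,(d-2)(1-a)^{d-3}\,w\,dw\,da .
$$
In particular $\sum_jc_j=(d-1)\,c_{area}$.
\end{Lemma}

\begin{proof}
Consider the Lebesgue measure on pairs consisting of a surface of arbitrary area and a cylinder of kind $j$ on it. As coordinates take the period of a saddle connection crossing the cylinder once, and $d-1$ periods of saddle connections in the complement of the cylinder. The twist and the height vary freely while the complement stays fixed. After integration over the twist the measure becomes $d\nu\,dt$, where $t$ is the area of the cylinder and $\nu$ is a measure on the complements.

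The measure $\nu$ is $\SL$-invariant and homogeneous of degree $2d-2$. Consider the complements with $w\le W$ and with area at most $B$. By invariance their measure is proportional to $W^2$, and by homogeneity it is then a constant times $W^2B^{d-2}$.

The measure $\mu$ is obtained by rescaling surfaces of area at most one to area one. So the mean number of cylinders with circumference at most $W$ and area in an interval $J$ is proportional to
$$
\iint_{\substack{t+B\le1\\ t/(t+B)\in J}}W^2(t+B)\,B^{d-3}\,dB\,dt=\frac{W^2}{d}\int_J(1-a)^{d-3}\,da .
$$
The definition of $c_j$ fixes the factor. The last assertion holds because the mean of $a$ for this density is $1/(d-1)$.
\end{proof}

\begin{proof}[Proof of theorem~\ref{th:tail}]
Let $n_T(S)$ be the number of cylinders on $S$ with $F_j(h)/w>T$, where $j$, $w$ and $h$ are the kind, circumference and height. Such a cylinder has $h\le L$ and $w\le10L/T$. By lemma~\ref{lm:density} with $a=wh$,
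\begin{align*}
\int n_T\,d\mu&=2\pi(d-2)\sum_jc_j\int_0^L\!\!\int_0^{F_j(h)/T}(1-wh)^{d-3}\,w^2\,dw\,dh\\
&=\frac{2\pi(d-2)}{3T^3}\sum_jc_j\int_0^LF_j(h)^3\,dh+O(T^{-4}).
\end{align*}
We have $\int_0^1(1-h^2)^{3/2}dh=3\pi/16$. In the Abelian case all cylinders are of kind $1$, so $c_1=(d-1)c_{area}$. In both cases we obtain
\begin{equation}
\label{eq:mean}
\int n_T\,d\mu=\kappa L^4T^{-3}+O(T^{-4}).
\end{equation}

Take $\eta=1/30$ in lemma~\ref{lm:outside}, so that $\eps=T^{-29/30}$. Let $\cB$ be the union of $\cB_T$ and of the set of surfaces having a complicated piece of area and width at most $D\eps$. By lemma~\ref{lm:complicated},
$$
\mu(\cB)=O(\eps^{22/7})=O(T^{-3-1/60}).
$$

Let $S\notin\cB$. If $\ell(S)>\eps$, let $\Gamma$ be empty. Otherwise let $\Gamma$ consist of all saddle connections parallel to the shortest one. They are homologous or \^homologous, so their lengths are at most $2\eps$. If the set $Z$ of lemma~\ref{lm:outside} is nonempty, it is a piece of area and width at most $D\eps$, and hence a single cylinder. Lemmas~\ref{lm:outside} and~\ref{lm:count} give
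$$
N(S,L)=F_j(h)/w+O(T^{59/60}),
$$
where $j,w,h$ refer to $Z$, and the first term is omitted if $Z$ is empty.

For large $T$, a cylinder counted by $n_{T/2}$ has circumference and area at most $\eps$. It is therefore a component of $S\setminus\Gamma$, and it equals $Z$. So with $T_\pm=T\pm CT^{59/60}$ and a suitable $C$,
\begin{equation}
\label{eq:sandwich}
n_{T_+}\le\mathbf 1_{\{N(\cdot,L)>T\}}\le n_{T_-}\qquad\text{outside }\cB .
\end{equation}

It remains to bound the integral of $n_{T_+}$ over $\cB$. By~\eqref{eq:tall}, the cylinders with $h>w$ contribute at most $D\mu(\cB)$. The others have circumference at most $\eps$ and area at most $\eps^2$, so by lemma~\ref{lm:density} they contribute $O(\eps^4)$. Integrating~\eqref{eq:sandwich} we get
$$
\int n_{T_+}d\mu-O(T^{-3-1/60})\le\mu\{N(\cdot,L)>T\}\le\int n_{T_-}d\mu+O(T^{-3-1/60}).
$$
Since $T_\pm^{-3}=T^{-3}+O(T^{-3-1/60})$, the theorem follows from~\eqref{eq:mean}.
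\end{proof}

\appendix
\section{Counting long saddle connections}

\begin{proof}[Proof of corollary~\ref{cor:Lp}]
For $L\ge1$ the disc of radius $L$ is a union of $O(L^2)$ sectors of angle at most $L^{-2}$. Each sector is mapped into the disc of radius $2$ by an element of $\SL$. By invariance of $\mu$,
$$
\|N(\cdot,L)\|_q\le CL^2\,\|N(\cdot,2)\|_q .
$$
Choose $q$ with $p<q<3$. By the Main Theorem the functions $N(\cdot,L)/L^2$ are bounded in $L^q$. Together with convergence almost everywhere, this gives convergence in $L^p$.
\end{proof}

\begin{proof}[Proof of corollary~\ref{cor:triples}]
We may assume that $S$ has area one. Let $\cM$ be its orbit closure.

Suppose that the orbit is closed. Let $v$ be the longest vector of a triple. Apply the element of $\SL$ which scales the direction of $v$ by $1/|v|$ and the perpendicular direction by $|v|$. All three vectors get length at most $1+A$. Hence
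$$
N_3(S,R)\le3\,N(S,R)\cdot\sup N(\cdot,1+A)^2,
$$
where the supremum is over the $\SL$-orbit of $S$. It is finite by the Main Theorem. The decomposition into sectors used above shows that $N(S,R)=O(R^2)$.

Suppose that the orbit is not closed. Choose $L$ with $2L^2\le A$, and put
$$
\Omega=\{(x,y):|x|<y,\ L/2<y<L\}.
$$
Any two vectors in $\Omega$ have cross product at most $A$ in absolute value. Let $g_t=\diag(e^t,e^{-t})$ with $t\ge0$, and let $r_\theta$ be the rotation by $\theta$. If $g_tr_\theta v\in\Omega$, then $|v|\le2Le^t$, and $r_\theta v$ is within angle $e^{-2t}$ of the vertical. So a given triple is counted by $N_\Omega(g_tr_\theta S)^3$ only for a set of $\theta$ of measure at most $4e^{-2t}$, and
\begin{equation}
\label{eq:circle}
\int_0^{2\pi}N_\Omega(g_tr_\theta S)^3\,d\theta\le4e^{-2t}N_3(S,2Le^t).
\end{equation}

By~\cite{EMM}, for every continuous function $\psi$ with compact support,
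$$
\lim_{u\to\infty}\frac1{2\pi u}\int_0^u\!\!\int_0^{2\pi}\psi(g_tr_\theta S)\,d\theta\,dt=\int\psi\,d\mu .
$$
The function $N_\Omega^3$ is lower semicontinuous, and its integral is infinite by theorem~\ref{th:lower}. So we can take $0\le\psi\le N_\Omega^3$ with arbitrarily large integral. It follows that the left-hand side of~\eqref{eq:circle} is unbounded in $t$. Hence $N_3(S,R)/R^2$ is unbounded.
\end{proof}

\end{document}
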